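# The Cauchy problem for self-gravitating domain walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Einstein equations coupled, through Israel's junction conditions, to a thin timelike wall of constant positive tension. We prove local existence, geometric uniqueness and Cauchy stability for piecewise smooth data in every spacetime dimension at least four. No symmetry, smallness or analyticity is assumed, and the cosmological constant may jump across the wall. The proof rests on a gauge in which the energy flux of the linearised gravitational field into the wall is exactly balanced by a positive wall energy.

## 1. Introduction

### 1.1 The problem

Let $\Sigma$ be a manifold of dimension $d\ge3$, and let $S\subset\Sigma$ be a properly embedded, co-oriented hypersurface. Neither needs to be compact. Let $M$ be a neighbourhood of $\Sigma=\{t=0\}$ in $\mathbb R\times\Sigma$, and put $W=M\cap(\mathbb R\times S)$.

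A field is *piecewise smooth* if it is smooth off $W$ and smooth up to $W$ from each side. All fields below are piecewise smooth unless stated otherwise. On $W$ we write
$$[f]=f_+-f_-,\qquad \langle f\rangle=\tfrac12(f_++f_-).$$
A *piecewise diffeomorphism* is a homeomorphism that preserves $W$ and its sides and is a diffeomorphism up to $W$ on each side.

A *wall metric* is a piecewise smooth Lorentzian metric $g$ that makes $\Sigma$ spacelike and induces the same Lorentzian metric $h$ on $W$ from both sides. Let $\nu_\pm$ be the unit normals of $W$, both pointing from $-$ to $+$. Let $K_\pm=g(\nabla\nu_\pm,\cdot)$ be the second fundamental forms and $H_\pm$ their traces. A *solution* is a wall metric satisfying
$$G(g):=\operatorname{Ric}-\tfrac12Rg+\Lambda g=0\quad\text{off }W,\tag{1}$$
$$[K]=-\kappa h\quad\text{on }W.\tag{2}$$
Here $\Lambda$ is locally constant off $W$, and $\kappa>0$ is locally constant on $W$.

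Equation (2) is Israel's junction condition [Is] for a wall of tension $\sigma$, with $\kappa=8\pi\sigma/(d-1)$. This system is the standard thin-wall model of domain walls [IS], vacuum bubbles [CD, BGG] and Randall–Sundrum branes [RS]. It is a free boundary problem. We have fixed $W$ as a set, so the motion of the wall is encoded in $g$.

Let $D$ be the connection of $h$, and let Latin indices be tangent to $W$. The Codazzi and Gauss equations read
$$G_{\nu a}=D^bK_{ab}-D_aH,\qquad G_{\nu\nu}=\tfrac12(H^2-|K|^2-R_h)+\Lambda .$$
Hence every wall metric satisfying (2) also satisfies
$$[G_{\nu a}]=0,\qquad [G_{\nu\nu}]=[\Lambda]-(d-1)\kappa\langle H\rangle.\tag{3}$$
For a solution it follows that
$$H_\pm=\frac{[\Lambda]}{(d-1)\kappa}\mp\frac{d\kappa}{2}.\tag{4}$$

### 1.2 The result

*Initial data* consist of:

- a piecewise smooth Riemannian metric $\gamma$ on $\Sigma$;
- a piecewise smooth second fundamental form $\beta$;
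- the angles $\omega_\pm=g(\nu_\pm,N_\pm)$ along $S$, where $N$ is the future unit normal of $\Sigma$.

As in any initial-boundary value problem, there are compatibility conditions at $S$. Suppose that $(\gamma,\beta)$ satisfies the vacuum constraints, with constant $\Lambda$, off $S$. On each side, (1) then determines the Taylor series of $g$ in Gaussian coordinates based on $\Sigma$.

Equation (4) is a second-order equation for a hypersurface, and $S$ is non-characteristic for it. So it determines on each side the Taylor series of a hypersurface leaving $S$ at angle $\omega_\pm$. Express the first and second fundamental forms of this hypersurface in its own Gaussian coordinates based on $S$. This gives formal series $h_\pm$ and $K_\pm$.

We call the data **admissible** if they satisfy the constraints and
$$h_+=h_-,\qquad K_+-K_-=-\kappa h_+$$
as formal series. The data of any solution are admissible.

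Fix a collar of $S$ in $\Sigma$, with transverse coordinate $x$. A *lens* for $g$ is a compact set $L=\{0\le t\le\tau\}\subset M$ such that:

- $\tau\in C^\infty(\Sigma)$ is independent of $x$ near $S$;
- on $L$, the field $\partial_t$ is timelike, and the level sets of $t$ and the graph of $\tau$ are spacelike.

For compact $\Sigma$ one may take $\tau$ constant, so that $L$ is a slab.

> **Theorem.** Let $d\ge3$ and $\kappa>0$.
>
> **(a) Existence.** Initial data are induced by a solution of (1)–(2) on a neighbourhood of $\Sigma$ if and only if they are admissible.
>
> **(b) Geometric uniqueness.** Two solutions with the same data are isometric near $\Sigma$, by a piecewise diffeomorphism that fixes $\Sigma$ pointwise.
>
> **(c) Cauchy stability.** Let $g$ be a solution and $L$ a lens for $g$. Suppose a sequence of admissible data converges to the data of $g$ in piecewise $C^\infty_{\rm loc}$. Then for large $j$ the $j$-th data set has a solution $g_j$ on all of $L$, and $g_j\to g$ in piecewise $C^\infty(L)$.

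Apart from the constraints, admissibility involves only the Taylor series of the data at $S$. For example, any solution of the constraints that agrees near $S$ with a slice of a spherical vacuum bubble is admissible. For small perturbations of this kind, (c) continues the solution after the gravitational waves have reached the wall.

### 1.3 Previous results and what is new

Without a wall, the theorem is the classical one of Choquet-Bruhat [CB]. With a wall, the best earlier results known to me are the following.

- **Continuous symmetry.** In spherical or planar symmetry the wall obeys an ordinary differential equation [IS, BGG]. Smith's recent development theorem for dust shells [Sm] is also spherically symmetric.
- **Linear theory.** Walls coupled to linearised gravitational waves were studied in [KIF, II].
- **Reflection symmetry.** Fournodavlos and Smulevici [FS] proved existence and geometric uniqueness for vacuum spacetimes with umbilic boundary, for $d=3$ and $\Lambda=0$. By doubling, this solves (1)–(2), for either sign of $\kappa$, when the two sides are mirror images. The wall is then the fixed set of the reflection and has no displacement of its own.
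- **Other interfaces.** Without symmetry, Luk and Rodnianski [LR] treated *null* shells. Andersson, Oliynyk and Schmidt [AOS] treated elastic bodies, whose surfaces carry no surface layer.
- **Prescribed boundary data.** An and Anderson treated one-sided problems with prescribed Dirichlet data, under a convexity condition [AA1], and with prescribed twisted Dirichlet data [AA2]. In (1)–(2) the boundary metric is an unknown.

To my knowledge, the theorem is the first nonlinear well-posedness result for a timelike Israel surface layer without any symmetry. For positive tension it removes the reflection symmetry needed to apply [FS]. It also covers unequal cosmological constants, as in vacuum decay, where reflection symmetry is impossible.

Negative tension, additional matter on the wall and optimal regularity are not treated. Some hypothesis on $\kappa$ is necessary. If $\kappa=0$, every timelike hypersurface of a vacuum spacetime satisfies (2), so (b) fails.

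### 1.4 Method

Our linear theory (§4) parallels, and takes its weight from, the strategy that Große and Murro [GM] used for the Dirac operator:

1. Symmetrise the equation so that the boundary condition cancels the boundary flux.
2. Make the system positive with a weight $e^{-\lambda t}$.
3. Construct a weak solution from the energy inequality, and prove that it is smooth.

Here the flux must cancel between three systems: the two sides and the wall. We write a metric perturbation as $u+\mathcal L_Xg$, where $X$ displaces the wall by a normal distance $\psi$. We put $u$ in harmonic gauge and impose
$$[u]=2\kappa\psi\,\big(h-(d-2)\,\nu^\flat\otimes\nu^\flat\big).$$
The tangential part of this condition is forced by the continuity of $h$. The normal part is a gauge choice, and it is the main new point. After an algebraic change of unknown, only one component jumps. That jump satisfies a wave equation on $W$, whose energy balances the bulk flux exactly.

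The term $\mathcal L_Xg$ loses derivatives, so we finish with a Nash–Moser iteration in the style of [SR].

Three further ideas are borrowed. Subtracting $\mathcal L_Xg$ is Alinhac's "good unknown" [Al], and a related shift is combined with Nash–Moser in [AA1]. Our jump condition is a two-sided, linearised relative of the twisted Dirichlet condition of [AA2]. Using the Codazzi equation to propagate the gauge comes from [FS].

## 2. Formal solutions

A field is *flat* if it vanishes to infinite order at $t=0$. A *formal solution* is a wall metric $g_0$ that satisfies (2) exactly and has $G(g_0)$ flat.

We may assume that $\partial_t$ is timelike near $\Sigma$. To arrange this, reparametrise by the flow of a timelike field whose two limits on $W$ agree and are tangent to $W$.

**Lemma 1.**

(i) Admissible data are induced by a formal solution.

(ii) Let $g,g'$ be solutions with the same data. After pulling back $g'$ by a piecewise diffeomorphism fixing $\Sigma$, the difference $g'-g$ is flat and the two metrics have the same normals $\nu_\pm$.

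(iii) In the situation of part (c), the formal solutions in (i) can be chosen to converge to $g$ near $L$.

*Proof.* Cut along $W$ and extend each side slightly past its boundary.

(i) By Borel's lemma, realise the series of §1.2 on each side by a smooth metric and a smooth embedding $\iota_\pm$ of a neighbourhood of $S$ in $\mathbb R\times S$. Cut along the images, and glue by $\iota_-\circ\iota_+^{-1}$.

Admissibility says that $[h]$ and $[K]+\kappa h_-$ are flat. In Gaussian normal coordinates $(y^a,z)$ for $W$ we have $K_{ab}=\frac12\partial_zg_{ab}$. So both errors are removed by adding to $g_+$ a flat tensor whose tangential components have suitable values and $z$-derivatives on $W$.

(ii) On each side, let $\phi_\pm$ match the Gaussian coordinates of $g$ and $g'$ based on $\Sigma$. Then $\phi_\pm^*g'-g$ is flat on that side.

Let $\phi_W:W\to W$ match the Gaussian coordinates of $h$ and $h'$ based on $S$. By (4), the data determine the Taylor series of the wall. Hence $\phi_\pm|_W$ agrees with $\phi_W$ to infinite order at $S$. Likewise $d\phi_\pm(\nu_\pm)$ agrees with $\nu'_\pm\circ\phi_W$ to infinite order.

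Change $\phi_\pm$ by flat terms so that both agreements are exact on $W$. The two maps then join to give the required piecewise diffeomorphism.

(iii) Carry out (i) in the Gaussian coordinates of $g$ and $h$. The Taylor coefficients converge to those of $g$ and of the inclusion of $W$.

The Taylor map in Borel's lemma is a continuous linear surjection of Fréchet spaces. It is therefore open, and null sequences lift to null sequences. So we can choose metrics converging to $g$ and embeddings converging to the inclusion, equal to these limits outside a small neighbourhood of $t=0$.

Extend the embeddings to maps of the two sides that fix $\Sigma$ and converge to the identity, and pull back. The flat errors corrected in (i) then tend to zero as well. ∎

## 3. Function spaces

Fix a formal solution $g_0$ and a lens $L$ for it. Put $\Omega=\{t\le\tau\}\subset\mathbb R\times\Sigma$. A field on $\Omega$, or on $W\cap\Omega$, is *causal* if it vanishes for $t\le0$. Causal fields are supported in $L$.

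Write $|\cdot|_k$ for the piecewise $C^k$ norm. For causal fields we have the Sobolev and trace inequalities on $\Omega$, and
$$|f|_j\le C|f|_i^{\frac{k-j}{k-i}}\,|f|_k^{\frac{j-i}{k-i}}\qquad(i<j<k).\tag{5}$$
To see this, straighten $\Omega$ to a half-cylinder by $t\mapsto t-\tau$.

**Constants.** Each constant below depends only on:

- $d,\kappa,\Lambda$, the collar and the compact set $\{\tau\ge0\}$;
- upper bounds for finitely many derivatives of $g_0$ and $\tau$;
- the margins in the timelike and spacelike conditions.

In particular, if $\tau=T\chi$ with $\chi$ fixed, the constants are uniform as $T\to0$.

**A parameter.** For the uniqueness proof we allow $g_0$ and all fields to depend smoothly on $s\in\mathbb R/\mathbb Z$, provided that $\nu_\pm$ do not depend on $s$. Then $|\cdot|_k$ includes $s$-derivatives, and integrals include $ds$.

**Adapted coordinates.** Near $W$, tensor components refer to Gaussian normal coordinates $(y^a,z)$ of $g_0$, taken at one fixed value of $s$. Thus $W=\{z=0\}$ and $\partial_z=\nu_\pm$ on $W$. Jumps of tensors are jumps of these components.

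Let $\mathcal V$ be the space of causal symmetric 2-tensors $v$ such that, on $W$,
$$(v_{z\mu})_\pm=0,\qquad[v_{ab}]=0,\qquad[\partial_zv_{ab}]+2\kappa v_{ab}=0.\tag{6}$$
Fix a small $\delta>0$. If $v\in\mathcal V$ and $|v|_3\le\delta$, then $L$ is a lens for $g=g_0+v$, and on $W$
$$g_{zz}=1,\quad g_{za}=0,\quad K_{ab}=\tfrac12\partial_zg_{ab},\quad[\partial_zg_{ab}]=-2\kappa h_{ab}.\tag{7}$$
So (2) and (3) hold for all such $g$, and only (1) remains to be solved.

**Extension.** Given causal fields $a,b$ on $W$, there is on either side a causal field with value $a$ and $z$-derivative $b$ on $W$. Take a cutoff in $x$ times $a+xc$, where $a$ and $c$ are extended independently of $x$, and $c$ is chosen to give the required derivative. This is a fixed linear operator that loses at most one derivative.

**Lemma 2.** For large $\theta$ there are linear maps $P_\theta:\mathcal V\to\mathcal V$ with
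$$|P_\theta f|_k\le C_{k}\,\theta^{l}|f|_{k+2-l}\quad(0\le l\le k+2),\qquad|f-P_\theta f|_2\le C\theta^{-1}|f|_5.\tag{8}$$
They enlarge supports in $s$ by at most $1/\theta$.

*Proof.* Use a $t$-independent partition of unity on the cut manifold. In each chart replace $f(p)$ by $\int f(p+q/\theta)\rho(q)\,dq$, where $\rho$ is a smooth bump function of integral one.

Choose the support of $\rho$ to consist of vectors close to $-\partial_t$. In charts at $W$, require also that they point into the given side. The resulting operator $R_\theta$ samples only points of $\Omega$ on that side, and it preserves causal fields. It satisfies
$$|R_\theta f|_k\le C_k\theta^l|f|_{k-l},\qquad |f-R_\theta f|_k\le C_k\theta^{-1}|f|_{k+1}.$$

For a causal symmetric tensor $f$, let $c$ be the extension with
$$c^\pm_{z\mu}=f^\pm_{z\mu},\quad c^+_{ab}=[f_{ab}],\quad c^-_{ab}=0,\quad\partial_zc^+_{ab}=[\partial_zf_{ab}]+2\kappa f^-_{ab},$$
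and with all other normal derivatives zero. Then $\Pi f=f-c$ is a projection onto $\mathcal V$ that loses at most two derivatives. Put $P_\theta=\Pi R_\theta$. ∎

## 4. A linear system with balanced flux

Let $g=g_0+v$ as above. A *coefficient* means a smooth function of the point and of the derivatives of $v$ of order at most two.

Let $E$ be a Euclidean vector bundle on the cut manifold, with its two restrictions to $W$ identified. Let $e$ be a unit section along $W$, and let $\mu>0$ be locally constant on $W$.

Choose a metric connection $\partial$ that agrees along $W$ from both sides and makes $e$ parallel. After parallel transport in $t$, we may take the bundle, $e$ and the connection to be independent of $t$. A change of connection only changes the lower-order terms below.

Consider the following system for a section $U$ of $E$ and a function $w$ on $W$:
$$\begin{aligned}
\Box_gU+A(U,\partial U)&=F&&\text{off }W,&&\text{(L1)}\\
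[U]&=w\,e&&\text{on }W,&&\text{(L2)}\\
[\partial_zU]+B(U_+,U_-)&=q&&\text{on }W,&&\text{(L3)}\\
\mu\,\Box_hw+e\cdot\langle\partial_zU\rangle+b(U_+,U_-)&=f&&\text{on }W.&&\text{(L4)}
\end{aligned}$$
Here $A,B,b$ are arbitrary linear maps whose entries are coefficients. The *plain system* is obtained by setting $w=0$ and dropping (L4).

**Proposition 3.** For causal data $F,q,f$, each of the two systems has a unique causal solution. Put $I_k=|F|_k+|q|_k+|f|_k$. There is $r_0=r_0(d)$ such that
$$|U|_k+|w|_k\le C_k\big(I_{k+r_0}+|v|_{k+r_0}I_{r_0}\big).\tag{9}$$

*Proof.* We treat (L1)–(L4). For the plain system, omit $w$ throughout.

Let $\|\cdot\|$ be the $L^2$ norm with weight $e^{-2\lambda t}$, on $\Omega$ or on $W\cap\Omega$. Let $\|\cdot\|_1$ also include first spacetime derivatives, taken tangentially for fields on $W$. Let $\|\cdot\|_{\rm top}$ be the weighted $L^2$ norm on $\{t=\tau\}$. For causal $Q$ and large $\lambda$, integrating $\partial_t(e^{-2\lambda t}|Q|^2)$ gives
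$$\lambda\|Q\|+\lambda^{1/2}\|Q\|_{\rm top}\le C\|\partial_tQ\|.\tag{10}$$

**Step 1: the energy inequality.** Suppose that $q$ is the trace, from both sides, of a causal field $Q$ supported in the collar. By reflecting in $x$ and cutting off, any sum of one-sided traces has this form, with a corresponding bound on $\|Q\|_1$. We claim that for large $\lambda$
$$\lambda\big(\|U\|_1+\|w\|_1\big)\le C\big(\|F\|+\|f\|+\|Q\|_1\big).\tag{11}$$

Moving $A,B,b$ into the data adds at most $C\|U\|_1$ to the right side, and this is absorbed for large $\lambda$. So assume that $A,B,b$ vanish.

The current
$$J^\alpha=g^{\alpha\beta}\partial_\beta U\cdot\partial_tU-\tfrac12(\partial_t)^\alpha\,g^{\beta\gamma}\partial_\beta U\cdot\partial_\gamma U$$
has divergence $\Box_gU\cdot\partial_tU+O(|U|^2+|\partial U|^2)$. Its energy density is positive definite in $\partial U$, both on the level sets of $t$ and on the top. Let $j$ be the analogous current of $w$ on $(W,h)$.

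Integrate $\operatorname{div}(e^{-2\lambda t}J)$ over both sides and $\mu\operatorname{div}_h(e^{-2\lambda t}j)$ over $W\cap\Omega$, and add. Using (10), we obtain for large $\lambda$
$$c\lambda\big(\|U\|_1^2+\|w\|_1^2\big)+c\|\partial U\|_{\rm top}^2\le C\|F\|\|U\|_1+\Big|\int_We^{-2\lambda t}\,\mathcal B\Big|,$$
where
$$\mathcal B=[\partial_zU\cdot\partial_tU]+\mu\,\Box_hw\,\partial_tw .$$
By (L2)–(L4),
$$\mathcal B=[\partial_zU]\cdot\langle\partial_tU\rangle+\big(e\cdot\langle\partial_zU\rangle+\mu\Box_hw\big)\partial_tw=q\cdot\langle\partial_tU\rangle+f\,\partial_tw.\tag{12}$$
Thus the total flux vanishes when $q$ and $f$ do.

The last term of (12) contributes at most $C\|f\|\|w\|_1$. For the first term, absorb the volume density into $Q$ and work on the side $x>0$. Write the boundary integral as the integral of an $x$-derivative, and integrate the term $Q\cdot\partial_t\partial_xU$ by parts in $t$. Since $\tau$ is independent of $x$ in the collar,
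$$\int_We^{-2\lambda t}Q\cdot\partial_tU_+=\int_{x>0}e^{-2\lambda t}\big((\partial_tQ-2\lambda Q)\cdot\partial_xU-\partial_xQ\cdot\partial_tU\big)-\int_{\rm top}e^{-2\lambda t}Q\cdot\partial_xU .$$
By (10), this is bounded by
$$C\|Q\|_1\big(\|U\|_1+\lambda^{-1/2}\|\partial U\|_{\rm top}\big).$$
The side $x<0$ is the same. Young's inequality now gives (11), and hence uniqueness.

**Step 2: higher derivatives.** Put
$$N_k=\sum_{|\alpha|\le k}\big(\|\partial^\alpha U\|_1+\|\partial^\alpha w\|_1\big),\qquad m_k=1+|v|_{k+3}.$$
By (5), coefficients have $C^{k+1}$ norm at most $C_km_k$, and $m_im_j\le Cm_{i+j}$. Also $m_0\le C$.

Choose finitely many $t$-independent vector fields $Z$ tangent to $W$, including $\partial_t$ and $\partial_s$. Choose them to span all directions except $\partial_x$ in a small collar, and all directions outside it.

For $|\alpha|\le k$, the pair $(Z^\alpha U,Z^\alpha w)$ satisfies (L2) exactly. It satisfies the other three equations with commutators added to the data:

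- In (L1), the commutator contains at most $k+1$ derivatives of $U$.
- In (L3), it consists of traces of at most $k$ derivatives of $U$.
- In (L4), it contains at most $k+1$ derivatives of $w$ and traces of at most $k$ derivatives of $U$.

By the Leibniz rule, their contribution to the right side of (11) is at most $C_k\sum_{j\le k}m_{k-j}N_j$.

Since $g^{xx}>0$ near $W$, equation (L1) can be solved for $\partial_x^2U$ there. This recovers the remaining derivatives, by induction on the number of $x$-derivatives. Altogether,
$$N_k\le C_k\lambda^{-1}N_k+C_k\Big(I_{k+1}+\sum_{j<k}m_{k-j}N_j\Big).$$
Choose $\lambda=\lambda_k$ to absorb the first term, and then remove the weights at the cost of a constant. Induction on $k$ gives
$$N_k\le C_k\sum_{j\le k}m_{k-j}I_{j+1}\le C_k(I_{k+1}+m_kI_1),$$
where the last step uses (5). Sobolev embedding gives (9).

**Step 3: existence.** Given (L2), the other equations are equivalent to
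$$\int g^{-1}(\partial U,\partial\Phi)+\int_W\mu\,h^{-1}(\partial w,\partial\varphi)=\int(A-F)\cdot\Phi+\int_W\big((B-q)\cdot\langle\Phi\rangle+(b-f)\varphi\big)\tag{13}$$
for all test sections with $[\Phi]=\varphi e$.

Choose a slab $[0,T']\times\Sigma'$ containing $L$, with $\Sigma'$ open and relatively compact. Extend $g$, $h$ and the coefficients to the slab, keeping the slices spacelike and $\partial_t$ timelike. No relation between $g$ and $h$ is needed outside $L$. Extend the data across $t=\tau$ by Seeley's reflection in $t$, which keeps them zero for $t\le0$.

Consider compactly supported sections on $\Sigma'$ with $[\Phi]=\varphi e$. Let $\mathcal H$ be their completion in the norm
$$\|\Phi\|_{H^1(\Sigma'\setminus S)}+\|\varphi\|_{H^1(S\cap\Sigma')}.$$
Take increasing finite-dimensional spaces of such sections with dense union. On each of them, (13) is a linear second-order system of ordinary differential equations with positive definite leading matrix. Solve it with zero initial data. The solutions $U_n$ are flat at $t=0$.

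Testing with $e^{-2\lambda t}\partial_tU_n$ repeats Step 1 and gives a bound independent of $n$.

Next differentiate the equations in $t$ and $s$, and test in the same way. Each new term is either bounded by the energies up to that order, or becomes so after one integration by parts in $t$. The resulting endpoint terms are absorbed using (10). Hence all $t$- and $s$-derivatives of $U_n$ are bounded in $L^2(\mathcal H)$, uniformly in $n$. A weak limit $U$ solves (13), is smooth in $(t,s)$ with values in $\mathcal H$, and is flat at $t=0$.

At fixed time, the spatial principal part of (13) is coercive on $\mathcal H$ modulo $L^2$ terms, because $\partial_t$ is timelike. In a local frame containing $e$, localised translations tangent to $S$ preserve $\mathcal H$. Difference quotients therefore show that all tangential derivatives of every $\partial_t^jU$ lie locally in $\mathcal H$. The induction is first on the number of tangential derivatives and then on $j$. The same argument applies to $s$-derivatives, and in all directions away from $S$.

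Finally, (L1) gives the $x$-derivatives. So $U$ is piecewise smooth, and its restriction to $\Omega$ is the required solution. ∎

## 5. The linearised Einstein–Israel equations

Let $g=g_0+v$ as before. A prime denotes linearisation at $g$. For a symmetric tensor $u$ and a one-form $\Gamma$, put
$$\bar u=u-\tfrac12(\operatorname{tr}u)g,\qquad\Gamma(u)=\operatorname{div}\bar u,\qquad(\mathcal D\Gamma)_{\alpha\beta}=\nabla_{(\alpha}\Gamma_{\beta)}-\tfrac12g_{\alpha\beta}\operatorname{div}\Gamma .$$
The following standard identities hold off $W$ for any metric:
$$\begin{gathered}
G'u=-\tfrac12\Box\bar u+\mathcal D\Gamma(u)+(\text{order zero in }u),\qquad G'(\mathcal L_Xg)=\mathcal L_XG,\\
2\operatorname{div}\mathcal D\Gamma=\Box\Gamma+\operatorname{Ric}\Gamma,\qquad\Gamma(\mathcal L_Xg)=(\Box X+\operatorname{Ric}X)^\flat .
\end{gathered}\tag{14}$$
By (7), on each side of $W$ we have
$$(\mathcal L_Xg)_{zz}=2\partial_zX^z+X^z\partial_zg_{zz},\qquad(\mathcal L_Xg)_{za}=h_{ab}\partial_zX^b+\partial_aX^z+X^z\partial_zg_{za}.\tag{15}$$

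### 5.1 The reduced system

Let $u$ be a causal symmetric tensor and $\psi$ a causal function on $W$. Use the extension operator to define a causal vector field $X$ such that, on each side of $W$,
$$X=\psi\,\partial_z,\qquad\partial_zX^z=-\tfrac12(u_{zz}+\psi\,\partial_zg_{zz}),\qquad Y_a:=h_{ab}\partial_zX^b=-u_{za}-\partial_a\psi-\psi\,\partial_zg_{za}.$$
Put
$$\dot g=u+\mathcal L_Xg .$$
By (15), the conditions on $\partial_zX$ say exactly that $\dot g_{z\mu}=0$ on $W$.

Write $\equiv$ for equality on $W$ modulo terms of the form (coefficient) × (undifferentiated $u_\pm$ or $\psi$). Direct differentiation gives
$$\partial_z(\mathcal L_Xg)_{ab}=\psi\,\partial_z^2g_{ab}+\partial_zX^z\,\partial_zg_{ab}+D_aY_b+D_bY_a+\partial_a\psi\,\partial_zg_{zb}+\partial_b\psi\,\partial_zg_{za}.$$
When we substitute $Y$, the terms $\partial\psi\,\partial_zg$ cancel. Hence
$$\dot g_{ab}=u_{ab}+\psi\,\partial_zg_{ab},\qquad\partial_z\dot g_{ab}\equiv\partial_zu_{ab}-D_au_{zb}-D_bu_{za}-2D_aD_b\psi.\tag{16}$$
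The components of $\Gamma=\Gamma(u)$ satisfy
$$\Gamma_a\equiv\partial_zu_{za}+D^b\bar u_{ab},\qquad\Gamma_z\equiv\tfrac12\partial_zu_{zz}-\tfrac12h^{ab}\partial_zu_{ab}+D^au_{za}.\tag{17}$$
Since $H=\frac12h^{ab}\partial_zg_{ab}$, equations (16) and (17) give on each side
$$H'\dot g+\Gamma_z\equiv\tfrac12\partial_zu_{zz}-\Box_h\psi.\tag{18}$$

For a causal symmetric tensor $F$, the *reduced system* for $(u,\psi)$ is
$$\begin{aligned}
&G'u-\mathcal D\Gamma(u)=F,&&\text{(R1)}\\
&[u]=2\kappa\psi\,\big(h-(d-2)\,dz^2\big),&&\text{(R2)}\\
&[\partial_z\dot g_{ab}]+2\kappa\dot g_{ab}=0,\qquad[\Gamma(u)]=0,&&\text{(R3)}\\
&(d-1)\kappa\,\langle H'\dot g+\Gamma_z\rangle=-[F_{zz}].&&\text{(R4)}
\end{aligned}$$
By (7) and (16), condition (R2) implies $[\dot g_{ab}]=0$. So (R2) and (R3) imply $\dot g\in\mathcal V$.

**Lemma 4.** The reduced system is equivalent to a system (L1)–(L4) with $\mu=1/((d-2)\kappa)$.

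*Proof.* Let $\zeta\ge0$ be a cutoff that equals $1$ near $W$ and satisfies $\zeta|dz|_g^2\le\frac32$. Put
$$U=u-\tfrac12(\operatorname{tr}u)(g-\zeta\,dz^2),\qquad w=-2(d-2)\kappa\psi,\qquad e=dz^2 .$$
Choose the Euclidean fibre metric so that $e\cdot U=U_{zz}$ on $W$. We have
$$\operatorname{tr}U=-\tfrac12\big(d-1-\zeta|dz|_g^2\big)\operatorname{tr}u.$$
Since $d\ge3$, the map $u\mapsto U$ is invertible. On $W$ it is the same map from both sides. By (14), equation (R1) takes the form (L1).

Condition (R2) gives $[\operatorname{tr}u]=4\kappa\psi$, and therefore
$$[U]=w\,e,\qquad[\bar u_{ab}]=0,\qquad[u_{za}]=0 .$$
By invertibility, (R2) is equivalent to (L2). In particular $\psi$ is a linear function of $U_\pm$.

The tangential derivatives in (16) and (17) now have no jump. So (R3) reads
$$[\partial_zu_{ab}]\equiv0,\qquad[\partial_zu_{za}]\equiv0,\qquad[\partial_zu_{zz}]-h^{ab}[\partial_zu_{ab}]\equiv0 .$$
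This is equivalent to a condition $[\partial_zU]\equiv0$, which is (L3) with $q=0$.

Finally, $\partial_zU_{zz}\equiv\partial_zu_{zz}$. So (18) gives
$$2\langle H'\dot g+\Gamma_z\rangle\equiv e\cdot\langle\partial_zU\rangle+\mu\,\Box_hw,$$
and (R4) is (L4). ∎

### 5.2 The Newton step

Let $\mathcal F(v)$ equal $G(g_0+v)$ for $t\ge0$ and zero for $t\le0$. It is a causal field, because $G(g_0)$ and $v$ are flat. By (5),
$$|\mathcal F(v)|_k\le C_k(1+|v|_{k+2}).\tag{19}$$

**Proposition 5.** There is $r=r(d)\ge3$ with the following property. If $v\in\mathcal V$ and $|v|_r\le\delta$, there is $\dot g\in\mathcal V$ such that, with $\mathcal F=\mathcal F(v)$,
$$|\dot g|_k\le C_k\big(|\mathcal F|_{k+r}+|v|_{k+r}|\mathcal F|_r\big),\tag{20}$$
$$|\mathcal F+G'\dot g|_0\le C|\mathcal F|_r^2.\tag{21}$$
Moreover, $\dot g$ vanishes for each value of $s$ at which $\mathcal F$ vanishes identically.

*Proof.* Solve the reduced system with $F=-\mathcal F$. Proposition 3 and (5) give (20), and the same bound for $X$. The last assertion follows from uniqueness.

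To prove (21), work in $t\ge0$, where $\mathcal F=G$. By (14) and (R1),
$$G+G'\dot g=\mathcal D\Gamma+\mathcal L_XG.\tag{22}$$
We show that $\Gamma$ is quadratically small.

Linearising the Bianchi identity $\operatorname{div}G=0$ gives $\operatorname{div}(G'\dot g)=-(\operatorname{div}'\dot g)\,G$. So the divergence of (22) is
$$\tfrac12(\Box\Gamma+\operatorname{Ric}\Gamma)=-(\operatorname{div}'\dot g)\,G-\operatorname{div}\mathcal L_XG.\tag{23}$$

Since $\dot g\in\mathcal V$, we may differentiate (3) in the direction $\dot g$. Using (R4) and $[\Gamma]=0$, we get
$$[(G+G'\dot g)_{za}]=0,$$
$$[(G+G'\dot g)_{zz}]=[G_{zz}]-(d-1)\kappa\langle H'\dot g\rangle=(d-1)\kappa\,\Gamma_z .$$
Modulo undifferentiated $\Gamma$, we have on $W$
$$2(\mathcal D\Gamma)_{za}=\partial_z\Gamma_a+\partial_a\Gamma_z,\qquad2(\mathcal D\Gamma)_{zz}=\partial_z\Gamma_z-h^{ab}\partial_a\Gamma_b .$$
Tangential derivatives of $\Gamma$ have no jump. So (22) yields
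$$[\Gamma]=0,\qquad[\partial_z\Gamma_\alpha]+(B\Gamma)_\alpha=-2[(\mathcal L_XG)_{z\alpha}],\tag{24}$$
where the entries of $B$ are coefficients.

Equations (23) and (24) form a plain system. Its data are bilinear in $(\dot g,X)$ and $\mathcal F$, with at most two derivatives on each factor. By (9) and the bounds on $\dot g$ and $X$, after enlarging $r$ we have
$$|\Gamma|_1+|\mathcal L_XG|_0\le C|\mathcal F|_r^2 .$$
Now (22) gives (21). ∎

### 5.3 Linearised uniqueness

**Proposition 6.** Suppose that $\mathcal F(v)=0$, and that $\dot g\in\mathcal V$ satisfies $G'\dot g=0$. Then $\dot g=\mathcal L_Xg$ for a causal vector field $X$ that is continuous across $W$ and tangent to $W$.

*Proof.* Solve
$$(\Box X+\operatorname{Ric}X)^\flat=\Gamma(\dot g),$$
$$[X]=0,\qquad[(\mathcal L_Xg)_{za}]=0,\qquad[(\mathcal L_Xg)_{zz}]=2(d-2)\kappa X^z .$$
By (15), this is a plain system. Put $u=\dot g-\mathcal L_Xg$ and $\psi=X^z|_W$.

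By (14), $\Gamma(u)=0$ and $G'u=0$. So (R1) holds with $F=0$. By (7), $[(\mathcal L_Xg)_{ab}]=-2\kappa\psi h_{ab}$. Together with the conditions on $X$, this gives (R2).

Let $\xi$ be a causal extension of $X^a\partial_a|_W$ with $\partial_z\xi=0$ on $W$. Then $(\mathcal L_\xi g)_{z\mu}=0$ on $W$. The tangential part of $\mathcal L_\xi g$ and its $z$-derivative are $\mathcal L_\xi h$ and $2\mathcal L_\xi K_\pm$. Hence $\mathcal L_\xi g\in\mathcal V$.

It follows that
$$\dot g_1:=\dot g-\mathcal L_\xi g=u+\mathcal L_{X-\xi}\,g$$
lies in $\mathcal V$ and satisfies $G'\dot g_1=0$.

On $W$ we have $X-\xi=\psi\partial_z$ and $(\dot g_1)_{z\mu}=0$. So $X-\xi$ has the value and normal derivative prescribed in §5.1, and only these enter (R3) and (R4). Condition (R3) holds because $\dot g_1\in\mathcal V$ and $\Gamma(u)=0$. Condition (R4) holds because the linearisation of (3) gives $\langle H'\dot g_1\rangle=0$.

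Thus $(u,\psi)$ solves the homogeneous reduced system. By Lemma 4 and Proposition 3, $u=0$ and $\psi=0$. ∎

## 6. The iteration

**Proposition 7.** There is $\varepsilon_0>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and $|\mathcal F(0)|_0\le\varepsilon$, then there is $v\in\mathcal V$ with
$$\mathcal F(v)=0,\qquad|v|_k\le C_k\varepsilon^{4/5}\quad\text{for all }k.$$
If $\mathcal F(0)$ vanishes for $|s-s_0|\le3\varepsilon$, then $v=0$ at $s=s_0$. The number $\varepsilon_0$ has the uniformity described in §3.

*Proof.* Put $\theta_0=1/\varepsilon\ge4$ and $\theta_{j+1}=\theta_j^{3/2}$. Define
$$v_0=0,\qquad v_{j+1}=v_j+P_{\theta_j}\dot g_j,$$
where $\dot g_j$ is given by Proposition 5 at $v_j$. We prove by induction that
$$|v_j|_{r+2}\le\delta,\qquad|\mathcal F(v_j)|_0\le\theta_j^{-1}.\tag{25}$$
This holds for $j=0$. Assume it up to $j$. The constants below are independent of $j$ and $\varepsilon$.

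*High norms.* By (19) and (20), $|\dot g_i|_k\le C_k(1+|v_i|_{k+r+2})$ for $i\le j$. Put $l=r+4$. For $k\ge r+2$, (8) gives
$$1+|v_{i+1}|_k\le C_k\theta_i^{\,l}(1+|v_i|_k).$$
Now $\theta_0\cdots\theta_{j-1}\le\theta_j^2$, and $C_k^{\,j}\theta_j^{-l}$ is bounded in $j$. Hence for every $k$
$$|v_j|_k+|\mathcal F(v_j)|_k+|\dot g_j|_k\le C_k\theta_j^{3l}.\tag{26}$$
The exponent does not depend on $k$.

*Interpolation.* Interpolating between (25) and (26) with $k$ large gives
$$|\mathcal F(v_j)|_r\le C\theta_j^{-7/8}.$$
By (20), $|\dot g_j|_0\le C\theta_j^{-7/8}$. Interpolating with (26) again gives
$$|\dot g_j|_k\le C_k\theta_j^{-4/5}\qquad\text{for every }k.\tag{27}$$
The same bounds hold at the earlier steps. Therefore
$$|v_{j+1}|_k\le C_k\sum_{i\le j}\theta_i^{-4/5}\le C_k\varepsilon^{4/5}.$$
For small $\varepsilon_0$, this gives the first half of (25) for $j+1$.

*The new error.* By Taylor's formula,
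$$\mathcal F(v_{j+1})=\big(\mathcal F(v_j)+G'\dot g_j\big)+G'(P_{\theta_j}\dot g_j-\dot g_j)+O\big(|P_{\theta_j}\dot g_j|_2^2\big).$$
By (21), (8) and (27),
$$|\mathcal F(v_{j+1})|_0\le C\big(\theta_j^{-7/4}+\theta_j^{-9/5}+\theta_j^{-8/5}\big)\le\theta_j^{-3/2}$$
if $\varepsilon_0$ is small. This closes the induction. Only finitely many constants were used to choose $\varepsilon_0$.

By (27), $v_j$ converges in every $C^k$ norm. The limit $v\in\mathcal V$ satisfies $\mathcal F(v)=0$ and the stated bounds.

For the last assertion, step $j$ shrinks an $s$-interval on which $v_j$ and $\mathcal F(0)$ both vanish by at most $1/\theta_j$ at each end. The total loss is $\sum_j1/\theta_j\le2\varepsilon$. ∎

## 7. Proof of the theorem

**Existence near a compact set.** Let $g_0$ be given by Lemma 1(i), and let $Q\subset\Sigma$ be compact. Choose $\chi\in C^\infty(\Sigma)$, independent of $x$ near $S$, with $\chi>0$ on $Q$ and $\{\chi\ge0\}$ compact.

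For small $T$, the function $\tau=T\chi$ defines a lens. On it $|\mathcal F(0)|_0=O(T)$, while $\varepsilon_0$ is independent of $T$. So Proposition 7 gives a solution on this lens once $T$ is small.

Apply the same argument with time reversed. Both corrections are flat, so they join smoothly at $t=0$. We obtain a solution $g_Q$ near $Q$ with the given data. It has the same normals as $g_0$, and $g_Q-g_0$ is flat.

**Uniqueness (b).** Normalise $g$ and $g'$ as in Lemma 1(ii), and fix a compact set $Q\subset\Sigma$. Choose a smooth $a:\mathbb R/\mathbb Z\to[0,1]$ that equals $0$ near $s=0$ and $1$ near $s=\frac12$. Put
$$g_0^s=g+a(s)(g'-g).$$
The conditions (7) are affine in the metric, and $g'-g$ is flat. So near $\Sigma$ this is a family of formal solutions with the same normals.

Apply Proposition 7 to the family, with $\tau=T\chi$ and $T$ small. We get solutions $g^s$ that depend smoothly on $s$. Since $g_0^s$ is already a solution for $s$ near $0$ and near $\frac12$, the last part of the proposition gives $g^0=g$ and $g^{1/2}=g'$.

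Extend $\partial_sg^s$ by zero to $t\le0$. It lies in $\mathcal V$ and solves the linearised equation at $g^s$. By Proposition 6,
$$\partial_sg^s=\mathcal L_{X_s}g^s\qquad(t\ge0),$$
where $X_s$ is smooth in $s$, flat, continuous across $W$ and tangent to $W$.

Because $X_s$ vanishes on $\Sigma$, the flow $\phi_s$ of $-X_s$ exists for $0\le s\le\frac12$ on a future neighbourhood of $Q$. It consists of piecewise diffeomorphisms and satisfies $\partial_s(\phi_s^*g^s)=0$. Thus $\phi_{1/2}^*g'=g$.

The same argument applies to the past. Both maps agree with the identity to infinite order at $t=0$, so they join smoothly.

On each side, an isometry that fixes $\Sigma$ and preserves time orientation is unique near $\Sigma$, because its differential along $\Sigma$ is determined. Hence the isometries obtained for different $Q$ agree near $\Sigma$ on overlaps. They define an isometry between neighbourhoods of $\Sigma$, which proves (b).

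**Existence (a).** Necessity of admissibility was noted in §1.2. If $\Sigma$ is compact, take $Q=\Sigma$ above.

Otherwise choose a smooth proper function $\varrho\ge0$ on $\Sigma$, and put
$$Q_i=\{i-\tfrac13\le\varrho\le i+\tfrac43\}.$$
By the proof of (b), near $\Sigma\cap\{\varrho=i+1\}$ the solution $g_{Q_{i+1}}$ pulls back to $g_{Q_i}$ under the flow of a flat vector field tangent to $W$. Cut this field off outside a small neighbourhood of that level set, and replace $g_{Q_{i+1}}$ by its pullback under the resulting flow.

These changes have disjoint supports and preserve the data. Consecutive solutions now coincide near the level sets, so together they define a solution on a neighbourhood of $\Sigma$.

**Stability (c).** By Lemma 1(iii), there are formal solutions $g_{0,j}$ with the given data that converge to $g$ near $L$. For large $j$, the set $L$ is a lens for $g_{0,j}$, and all constants are uniform in $j$.

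Since $G(g_{0,j})\to G(g)=0$ on $L$, Proposition 7 applies with $\varepsilon=\varepsilon_j\to0$. It gives solutions $g_j=g_{0,j}+v^{(j)}$ on $L$ with $|v^{(j)}|_k\le C_k\varepsilon_j^{4/5}$ for all $k$. Hence $g_j\to g$ in piecewise $C^\infty(L)$. ∎
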